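\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\TC}{\mathrm{T}^C_{\mathrm{sph}}}
\newcommand{\THi}{\mathrm{T}^H_{\mathrm{sph}}}
\newcommand{\muhom}{\mu\mathrm{hom}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thr}{Theorem}[section]
\newtheorem*{thr*}{Theorem}
\newtheorem{lem}[thr]{Lemma}
\newtheorem{prop}[thr]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thr]{Remark}
\numberwithin{equation}{section}

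\begin{document}
\title{Sphere traces and Verma modules for nonabelian gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Gaiotto--Okazaki conjecture~\cite{GO} for all conical quiver gauge theories with isolated massive vacua. The sphere trace on the quantized Coulomb branch is a linear combination of traces of Verma modules, the coefficients are characters of Verma modules over the quantized Higgs branch, and the same holds with the branches exchanged. The proof works for any conical $(G,N)$ whose vacua are massive, topologically trivial and distinguished by the vector multiplet scalar. We also show that the Coulomb branch of such a theory has a symplectic resolution.
\end{abstract}

\section{Introduction}

Let $G\ne 1$ be a connected reductive group acting linearly on $N$. This pair has a quantized Coulomb branch~\cite{BFN} and a quantized Higgs branch. In the conical case each algebra carries a distinguished twisted trace, the sphere trace, given by an integral formula~\cite{GO}. The trace property was proved in~\cite{GHRWZ} for Higgs branches. For Coulomb branches it was proved by Zhang~\cite{Zh} in type $A$ and by Klyuev~\cite{Kl} in general, using his residue description of the algebra.

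The main conjecture of~\cite{GO} says which traces these are. If the vacua of the theory are isolated, massive and topologically trivial, then each vacuum should give a Verma module over each algebra. Each sphere trace should be a sum of Verma traces, weighted by the Verma characters of the \emph{other} algebra. This paper proves the conjecture, under one extra condition that is automatic for quivers.

We fix some notation. Let $T\subset G$ be a maximal torus of rank $r$, let $Y$ be its cocharacter lattice and $W$ the Weyl group. The flavor torus $F$ scales each irreducible summand of $N$. Let $\xi_1,\ldots,\xi_n$ be the weights of $T\times F$ on $N$, and let $\mu$ be the moment map of $V=N\oplus N^*$. We always assume that $(G,N)$ is \emph{conical}:
\[\sum_j|\xi_j(x,0)|>2\sum_{\alpha>0}|\alpha(x)|\qquad\text{for all nonzero }x\in\mf t_\R.\]
Fix $m\in\mf f_\R$ and $\zeta\in X^*(G)\otimes\R$. The word ``generic'' means outside a countable union of proper analytic subsets.

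Let $\mc A^C$ be the quantized Coulomb branch with $\hbar=1$ and flavors $b=\rmi m$. As in~\cite{Kl}, we write its elements as difference operators $a=\sum_{\lambda\in Y}a_\lambda r^\lambda$ on $\mf t$. Let $D$ be the Weyl algebra of $V$ and $\mc A^H=(D/D(\mu+\rmi\zeta)(\mf g))^G$. The sphere traces are
\begin{gather*}
\TC(a)=\frac1{|W|}\int_{\mf t_\R}a_0(\rmi x)\,e^{2\pi\rmi\zeta(x)}w_0(x)\,dx,\\
\THi(a)=\frac1{|W|}\int_{\mf t_\R}\langle a\rangle_x\,e^{2\pi\rmi\zeta(x)}w_0(x)\,dx,\qquad
w_0(x)=\frac{\prod_{\alpha>0}(2\sinh\pi\alpha(x))^2}{\prod_j2\cosh\pi\xi_j(x,m)}.
\end{gather*}
Here $Y$ has covolume one, and $\langle\cdot\rangle_x$ is the unique $(-e^{2\pi(x,m)})$-twisted trace on $D$ with $\langle1\rangle_x=1$. Both functionals satisfy $\mathrm T(aa')=\mathrm T(a'g(a))$. On the Higgs side $g=g^H=-e^{2\pi m}\in F$. On the Coulomb side $g=g^C$ multiplies $r^\lambda$ by $\varepsilon_\lambda e^{-2\pi\zeta(\lambda)}$, where $\varepsilon_\lambda=(-1)^{\sum_j\xi_j(\lambda,0)}$.

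Let $X=\mu^{-1}(0)^{ss}/\!/G$ be the Higgs branch for the stability condition $\zeta$. Suppose that $G$ acts freely on $\mu^{-1}(0)^{ss}$. Then each $p\in X^F$ has a lift that is fixed by the graph of a homomorphism $\sigma_p\colon F\to T$, and $\sigma_p$ is unique up to $W$.

\begin{defn*}
The theory $(G,N,\zeta)$ is \emph{massive} if
\begin{enumerate}
\item[(M1)] $G$ acts freely on $\mu^{-1}(0)^{ss}$;
\item[(M2)] the set $X^F$ is finite;
\item[(M3)] the orbits $W\sigma_p$, $p\in X^F$, are distinct.
\end{enumerate}
\end{defn*}

\begin{rem}
Conditions (M1) and (M2) express the hypothesis of~\cite{GO}. They imply (M3) for all quiver gauge theories and all abelian theories, see Remark~\ref{RemQuivers}. We do not know whether they imply (M3) in general. We do not consider disconnected groups or matter of non-cotangent type.
\end{rem}

These conditions involve only the Higgs branch. They have the following consequence for the classical Coulomb branch $\mc M_b$ with flavors $b\in\mf f$. Recall that $\mc M_b$ maps to $\mf t/W$ and has an action of the torus $F^!$ with cocharacter lattice $X^*(G)$.

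\begin{thr*}[Theorem~\ref{ThrFixed}]
Suppose that the theory is conical and massive. Then $\mc M_0$ has a projective symplectic resolution. For generic $b$ the variety $\mc M_b$ is smooth, and there is a bijection $p\mapsto p^!$ from $X^F$ to $\mc M_b^{F^!}$ such that $p^!$ lies over $\sigma_p(b)$.
\end{thr*}

Quantizing the attracting sets of $p$ and $p^!$ gives Verma modules $\Delta_p^H$ and $\Delta_p^C$. For such a module put $\Tr_\Delta(a)=\tr(\hat ga)$. Here $\hat ga=g(a)\hat g$, and $\hat g$ acts on the highest weight vector as $e^{2\pi\mu(m)}$ or $e^{2\pi\zeta}$ respectively. As in~\cite{ES}, the series is understood as this exponential times a rational function of $g$. Define
\[
f_p^H(m)=\prod_u\frac1{e^{\pi u(m)}-\varepsilon_ue^{-\pi u(m)}},\qquad
f_p^C(\zeta)=\prod_\beta\frac1{e^{\pi\zeta(\beta)}-\varepsilon_\beta e^{-\pi\zeta(\beta)}}.
\]
Here $u$ runs over the weights of $T_pX$ with $u(m)>0$, the sign $\varepsilon_u$ is the value of $u$ on $-1\in F$, and $\beta$ runs over the weights of $T_{p^!}\mc M_b$ with $\zeta(\beta)>0$. We can now state the main theorem.

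\begin{thr*}[Theorems~\ref{ThrCoulomb} and~\ref{ThrHiggs}]
Suppose that the theory is conical and massive and that $(m,\zeta)$ is generic. Then
\[
\TC=\sum_{p\in X^F}\omega_pf_p^H(m)\Tr_{\Delta_p^C},\qquad
\THi=\sum_{p\in X^F}\omega_pf_p^C(\zeta)\Tr_{\Delta_p^H},
\]
where $\omega_p$ is the fourth root of unity~\eqref{EqPhase}. Moreover,
\[\Tr_{\Delta^C_p}(1)=e^{2\pi\rmi\zeta(\sigma_p(m))}f_p^C(\zeta),\qquad \Tr_{\Delta^H_p}(1)=e^{2\pi\rmi\zeta(\sigma_p(m))}f_p^H(m).\]
In particular, the sphere partition function is
\[\frac1{|W|}\int_{\mf t_\R}e^{2\pi\rmi\zeta(x)}w_0(x)\,dx=\sum_{p\in X^F}\omega_p\,e^{2\pi\rmi\zeta(\sigma_p(m))}f_p^H(m)f_p^C(\zeta).\]
\end{thr*}

Gaiotto and Okazaki checked these formulas in examples and suggested studying the residues of the integrals. The Higgs formula for abelian $G$ was proved in~\cite{GHRWZ}, and a physical explanation through hemisphere partition functions was given in~\cite{BCZ}. Dinkins, Karpov and Krylov~\cite{DKK} related traces of Coulomb branch modules to vertex functions for ADE quivers with minuscule framing and for the Jordan quiver. Smoothness of a quiver Coulomb branch at the fixed point dual to a one-point quiver variety was conjectured in~\cite{DKL} and proved there in finite type. For quivers, the count of fixed points also follows from the equivariant Hikita isomorphism of the preprint~\cite{OA}, which we do not use.

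The main difficulty in the nonabelian case is that many polar hyperplanes meet at one point, and their poles compete with the zeros of $\prod\sinh^2\pi\alpha$. In Section~\ref{SecResidues} we interpret these zeros as the Euler class of the three moment map equations, adapting an idea of Martin~\cite{Ma}. This locates the nonzero residues and computes the leading ones. Sections~\ref{SecFixed} and~\ref{SecCoulomb} show that there are few enough twisted traces on $\mc A^C$ for this to determine $\TC$. In Section~\ref{SecHiggs} we identify each residue of $\THi$ by its classical support.

\section{Vacua}
\label{SecVacua}

Let $\mc H$ be the arrangement of hyperplanes in $\mf t_\R^*$ spanned by weights of $N$. We start with a generic $\zeta$ and assume from now on that the theory is massive. Let $\mf C$ be the intersection of $X^*(G)\otimes\R$ with the face of $\mc H$ containing $\zeta$. By the Hilbert--Mumford criterion, all elements of $\mf C$ define the same semistable locus. We fix $\theta\in\mf C\cap X^*(G)$ with $\theta(Y)=\Z$, and let $\zeta$ vary in $\mf C$.

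Choose a maximal compact subgroup $K\subset G$ compatible with $T$, and a Hermitian form on $N$ invariant under $K$ and the compact part of $F$. The real moment map is $\mu_\R(v)(e)=(ev,v)$ for $e\in\rmi\mf k$. A \emph{vacuum} is a vector $v\in V$ with
\[\mu(v)=0,\qquad\mu_\R(v)=\zeta.\]
By the Kempf--Ness theorem, $X$ is the set of $K$-orbits of vacua. A hyperk\"ahler rotation and a rescaling identify vacua with solutions of $\mu=-\rmi\zeta$, $\mu_\R=0$. Hence $X_\zeta=\mu^{-1}(-\rmi\zeta)/G$ is a smooth affine variety, and $X_\zeta^F$ is in bijection with $X^F$.

For $s\in T\times F$ let $V^s$ be its fixed space and $G^s$ the identity component of its centralizer in $G$. On $V^s$ both moment maps vanish on the root spaces outside $\mf g^s$, so they restrict to the moment maps of $G^s$. Therefore the semistable $G^s$-orbits in $V^s\cap\mu^{-1}(0)$ are the orbits of the vacua that lie in $V^s$.

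Let $p\in X^F$. The scaling action on $V$ fixes $p$ by (M2). So we can choose a vacuum $v_p$ over $p$ and a cocharacter $\rho_p\in Y$ such that $v_p$ is fixed by the graph of $\sigma_p$ and has $\rho_p$-degree one. Let $L_p$ be the centralizer of $\sigma_p$, and let $V_p\subset V$ be the fixed space of its graph.

The space $T_pX$ is the only cohomology of the complex $\mf g\to V\to\mf g^*$ at $v_p$. Grade it by $\rho_p$ as a subquotient of $V$, and let $F$ act through the graph of $\sigma_p$. We get isomorphisms of $F$-modules
\begin{equation}\label{EqTangent}
V_k\cong\mf g_{k-1}\oplus\mf g_{k+1}\oplus(T_pX)_k,\qquad (V_p)_k\cong(\mf l_p)_{k-1}\oplus(\mf l_p)_{k+1}.
\end{equation}
The second one holds because $(T_pX)^F=0$. In particular $\dim V_p=2\dim L_p$.

By freeness $\rho_p(-1)=\sigma_p(-1)$. So $\mf l_p$ lives in even degrees, $V_p$ lives in odd degrees, and $\varepsilon_u=(-1)^{k+1}$ for a weight $u$ of $(T_pX)_k$. Let $T_p^+X$ be the sum of the weight spaces with $u(m)>0$. We define
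\begin{equation}\label{EqPhase}
\omega_p=\rmi^{-\sum_kk\dim(T_p^+X)_k}.
\end{equation}

\begin{lem}\label{LemVacua}
Let $s=(t,f)\in T\times F$, where $f$ generates a Zariski dense subgroup of $F$. If $V^s$ contains a vacuum, then $t\in W\sigma_p(f)$ for a unique $p\in X^F$. For $t=\sigma_p(f)$ we have $(G^s,V^s)=(L_p,V_p)$, and the vacua in $V_p$ form one orbit of $K\cap L_p$.
\end{lem}
\begin{proof}
The class $p$ of a vacuum $v\in V^s$ is fixed by $f$, hence by $F$. By freeness $v$ is fixed by the graph of a unique homomorphism $\sigma\colon F\to G$, and $\sigma(f)=t$. By density $\sigma$ takes values in $T$ and is determined by $t$. By (M3) so is $p$. Two vacua in $V_p$ therefore differ by an element of $K$, and this element commutes with $\sigma_p$ by freeness.
\end{proof}

\begin{rem}\label{RemQuivers}
Assume only (M1) and (M2). Then (M3) says that the finite set $(V_p\cap\mu^{-1}(-\rmi\zeta))/L_p$ is one point for each $p$. If $G$ is a torus this is clear, because $V_p$ has $r$ pairs of opposite weights and they span $\mf t^*$. For a quiver theory, $(L_p,V_p)$ again comes from a quiver. Its closed free orbits are simple modules over a deformed preprojective algebra. By~\cite[Theorem~1.2]{CB}, a fiber of the moment map that contains a simple module is irreducible. So (M3) holds.
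\end{rem}

\section{Fixed points on the Coulomb branch}
\label{SecFixed}

Fix $b\in\mf f$ and let $A=\CC[\mc M_b]$. We use Webster's extended BFN category $\Lambda$ at $\hbar=0$, see~\cite[Section~3]{W1} and~\cite[Section~2]{W2}.

Choose $\epsilon\in\mf f_\R$ with coordinates in $(0,1)$ such that $e^{2\pi\rmi\epsilon}$ generates a Zariski dense subgroup of $F$. The root walls $\alpha(\eta)\in\Z$ and the matter walls $\xi_j(\eta,\epsilon)\in\Z$ cut $\mf t_\R$ into bounded \emph{alcoves}, and no wall is of both kinds. An alcove $\eta$ defines an Iwahori subgroup $I_\eta$ and a lattice $N_\eta\subset N((z))$. They contain the affine roots and weights that are positive at $(\eta,\epsilon)$. Put $\mc T_\eta=G((z))\times^{I_\eta}N_\eta$.

The objects of $\Lambda$ are the alcoves. The space $\Hom(\eta,\eta')$ is the $G((z))\times F$-equivariant Borel--Moore homology of $\mc T_\eta\times_{N((z))}\mc T_{\eta'}$, specialized at $b$. It is graded by $\pi_1(G)$, and hence by $\Z$ through $\theta$. The algebra $\CC[\mf t]^W$ acts centrally. We need the following standard properties.
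\begin{enumerate}
\item If $\eta_0$ is adjacent to $0$, then $\End(\eta_0)$ is the algebra of $|W|\times|W|$ matrices over $A$. Let $o$ be a summand of $\eta_0$ with $\End(o)=A$.
\item Each $w\in\widehat W=W\ltimes Y$ gives an isomorphism $\eta\to w\eta$. Up to a sign, its degree is $\theta(w\cdot0)$.
\item Let $\nu\in\mf t_\R$ and $s=e^{2\pi\rmi(\nu,\epsilon)}$. Consider the morphisms between alcoves adjacent to $\nu$ that are supported over the parahoric subgroup of $\nu$. They form an algebra $R_\nu$ in degree zero. It is the $F$-equivariant version of the algebra $R$ of Appendix~\ref{SecAppendix} for $(G^s,N^s)$, specialized at $b$.
\item For each $w\in\widehat W$ choose a generic segment from $\eta$ to $w^{-1}\eta'$. Compose the wall-crossing morphisms along it (Demazure operators at root walls), and then apply $w$. The resulting morphisms $\psi_w$ form a basis of $\Hom(\eta,\eta')$ over $\CC[\mf t]$.
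\end{enumerate}
Property 4 is the usual Bruhat cell argument. A segment crosses each wall at most once, so $\psi_w$ is supported over the closure of the corresponding cell and is the fundamental class over the cell itself.

Let $M\neq0$ be a graded $\Lambda$-module with all $M(\eta)$ finite-dimensional. Its \emph{support} is the union of the closures of the alcoves $\eta$ with $M(\eta)_0\ne0$. There are finitely many $\widehat W$-orbits of alcoves, so by property 2 the support is compact and nonempty. A \emph{lowest point} of $M$ is a point of the support at which $\theta$ is minimal.

\begin{lem}\label{LemLowest}
Every lowest point $\nu$ of $M$ lies in $\widehat W\sigma_p(\epsilon)$ for some $p\in X^F$. Suppose that $\nu$ is also a lowest point of every composition factor of $M$. Then $M$ is a direct sum of copies of one simple module, and $\CC[\mf t]^W$ acts on it by evaluation at $\sigma_p(b)$.
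\end{lem}
\begin{proof}
Let $M_\nu$ be the sum of $M(\eta)_0$ over the alcoves adjacent to $\nu$. It is a nonzero $R_\nu$-module. It is killed by the ideal $I$ generated by the alcoves that contain points with $\theta<\theta(\nu)$.

If $V^s$ contained no vacuum, then Proposition~\ref{PropAppendix} and the graded Nakayama lemma over $\CC[\mf f]$ would give $I=R_\nu$. So the first claim follows from Lemma~\ref{LemVacua}. In particular the set of lowest points is discrete.

After a shift of the grading we may assume that $\nu=\sigma_p(\epsilon)$. The torus $F$ acts on $V_p$ through the center of $L_p$. So $R_\nu$ is the algebra $R$ without flavors, with the origin of $\mf t$ moved to $\sigma_p(b)$. By Proposition~\ref{PropAppendix}, $R_\nu/I$ is a matrix algebra, and $\CC[\mf t]^W$ acts on it by evaluation at $\sigma_p(b)$.

We claim that every degree zero morphism between alcoves adjacent to $\nu$ acts on $M_\nu$ as an element of $R_\nu$. It is enough to consider $\psi_w$ with $\theta(w^{-1}\nu)=\theta(\nu)$, for a segment close to $[\nu,w^{-1}\nu]$. If $w\nu=\nu$, then $w$ lies in the Weyl group of $L_p$ by the choice of $\epsilon$, and $\psi_w\in R_\nu$. Otherwise $\theta$ is constant on the nontrivial segment $[\nu,w^{-1}\nu]$. By discreteness this segment has a point outside the support. Then $\psi_w$ passes through an alcove $\eta$ with $M(\eta)_0=0$, so it acts by zero.

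Hence $M_\nu$ is a sum of copies of one simple module over the algebra of these morphisms. Under the last hypothesis the exact functor $M'\mapsto M'_\nu$ kills no nonzero subquotient of $M$. So $M_\nu$ generates $M$, and its simple summands generate isomorphic simple submodules.
\end{proof}

We view $\theta$ as a cocharacter of $F^!$ and write $\mc M_b^\theta$ for its fixed point scheme.

\begin{prop}\label{PropFixed}
For every $b$ the scheme $\mc M_b^\theta$ has at most $|X^F|$ points, and each of them lies over some $\sigma_p(b)$. Suppose that the $\sigma_p(b)$ are distinct in $\mf t/W$. Then $\mc M_b^\theta$ is reduced, has at most one point over each $\sigma_p(b)$, and consists of smooth points of $\mc M_b$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{LemLowest} to a sum of two simple modules. We see that there is at most one simple module $E_p$ with lowest point $\sigma_p(\epsilon)$, and that every finite-dimensional graded simple module is a shift of some $E_p$.

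Adjacent alcoves separated by a root wall are isomorphic. The two morphisms across a matter wall compose to a nonzero polynomial. Hence $\Hom(o,\eta)$ embeds into $\Hom(o,\eta_0)=A^{|W|}$, so it is a finitely generated $A$-module.

Let $y$ be a fixed point with maximal ideal $\mf m$, and let $B=\CC[\mc M_b^\theta]/\mf m^2$. Then $M=\Hom(o,-)\otimes_AB$ is a finite-dimensional graded module with $M(o)=B$. It has a composition factor $E$ with $E(o)=A/\mf m$. This proves the first claim, and also the uniqueness of $y$ over $\sigma_p(b)$ when these points are distinct.

In that case the central character shows that all composition factors of $M$ are shifts of $E$. Since $M(o)$ lives in degree zero, they are all isomorphic to $E$. By Lemma~\ref{LemLowest} the module $M$ is semisimple. So $B$ is a semisimple $A$-module, which gives $B=\CC$.

Thus $\theta$ has no zero weight on $\mf m/\mf m^2$. The Hamiltonian $J$ of this action is invariant, so $J-J(y)\in\mf m^2$. Therefore the invertible operator $\{J,\cdot\}$ on $\mf m/\mf m^2$ factors through the Poisson bivector at $y$, and this bivector is nondegenerate. Vector fields then span the Zariski tangent space at $y$, so $y$ is a smooth point.
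\end{proof}

\begin{prop}\label{PropSmooth}
For generic $b$ the variety $\mc M_b$ is smooth, and $\mc M_0$ has a projective symplectic resolution.
\end{prop}
\begin{proof}
The finite conical set $\mc M_0^\theta$ is $\{0\}$. By~\cite{Be}, $\mc M_0$ has symplectic singularities. By~\cite{Ka} it has finitely many symplectic leaves, and the form $\Omega$ on a leaf extends to an equivariant projective resolution of its closure.

We first check that the attracting and repelling sets of $0$ meet each leaf in isotropic subvarieties. A component of the $\theta$-fixed locus in the resolution lies over $0$, so it is smooth and projective. The form $\Omega$ has nonzero conical weight, so it vanishes on this component. Being $\theta$-invariant, it also vanishes on the attracting and repelling cells of the component.

Suppose that $Z$ is an irreducible component of the singular locus of $\mc M_b$. It is a Poisson subvariety, and it has no fixed points by Proposition~\ref{PropFixed}. Let $\mc Z$ be the closure of the union of its dilations, in the family over the line $\CC b$. Then $\dim\mc Z=\dim Z+1$ and $\mc Z^\theta=\{0\}$. The zero fiber of $\mc Z$ is a union of leaves and has dimension $\dim Z$. So the attracting and repelling sets $\mc Z^\pm$ have dimension at most $\frac12\dim Z$.

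Lifting homogeneous systems of parameters from $\mc Z^\pm$, we get at most $\dim Z$ semi-invariant functions whose zero locus $\mc Z'$ meets $\mc Z^+\cup\mc Z^-$ only at $0$. The fiber of $\mc Z'\to\mc Z'/\!/\CC^\times$ through $0$ is then a point. By semicontinuity of fiber dimension, all points of $\mc Z'$ near $0$ are fixed. But $\mc Z'$ has positive dimension at $0$, a contradiction.

Finally, a conical symplectic singularity that has a smoothing by a Poisson deformation has a projective crepant resolution~\cite[Corollary~5.6]{Na}.
\end{proof}

\section{Residues}
\label{SecResidues}

From now on $m$ is generic, so that $g^H$ generates a Zariski dense subgroup of $F$. For $x\in\mf t$ put $s_x=(e^{2\pi x},g^H)$. The weights of $V^{s_x}$ are the $\pm\xi_j$ with $\cosh\pi\xi_j(x,m)=0$.

Consider integrands
\[\Phi(x)=e^{2\pi\rmi\zeta'(x)}f(x)Q(x).\]
Here $\zeta'\in\mf t_\R^*$, $f$ is a polynomial, and $Q$ is a $2\rmi Y$-periodic trigonometric polynomial divided by a power of $\prod_j\cosh\pi\xi_j$. We require $Q$ to decay exponentially in $\operatorname{Re}x$ at any positive distance from the poles. The functions $w_0$ and $\langle a\rangle_xw_0$ have this property by conicity.

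A \emph{flat} $\Pi$ is $\mf t$ or a nonempty intersection of hyperplanes on which $\prod_j\cosh\pi\xi_j$ vanishes. It is parallel to the complexification of a rational subspace $\Pi_\R$. A \emph{contour along $\Pi$} is an oriented cycle
\[\Big\{x+x'+\sum_{k=1}^dz_ke_k\ \Big|\ x'\in\Pi_\R,\ |z_k|=\delta_k\Big\},\qquad \delta_1\ll\cdots\ll\delta_d\ll1.\]
Here $x\in\Pi$, the set $x+\Pi_\R$ meets no smaller flat, and $e_1,\ldots,e_d$ is a basis of a complement to $\Pi_\R$ in $\mf t_\R$. Integration over it is an iterated residue transversal to $\Pi$, followed by an integral along $\Pi_\R$.

Suppose that $\zeta$ is not constant on $\Pi$. Choose $\lambda\in2Y\cap\Pi_\R$ with $\zeta(\lambda)>0$. Move a contour $C$ to $C+\rmi\lambda$ along a generic imaginary path in $\Pi$. By the residue theorem in one variable, the integral changes by finitely many integrals over contours $C'$ along hyperplanes in $\Pi$. Iterating, we get
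\[\int_C\Phi=\sum_{k\ge0}\sum_{C'}\int_{C'+\rmi k\lambda}\Phi\qquad\text{whenever }\zeta'(\lambda)>0.\]
We start with $\mf t_\R$ and repeat this step as long as possible, treating all $2\rmi Y$-translates of a contour in the same way. Only finitely many $\lambda$ are used. So for all $\zeta'$ near $\zeta$ we get an absolutely convergent expansion
\begin{equation}\label{EqContours}
\int_{\mf t_\R}\Phi=\sum_C\int_C\Phi,
\end{equation}
where each $C$ is a contour along a flat on which $\zeta$ is constant.

Since $\zeta$ vanishes on coroots, some of these flats can have positive dimension. Fix a chamber $\mf c$ of $\mc H$ whose closure contains $\mf C$, and take $\zeta'\in\mf c$ near $\zeta$. We can continue the process with $\zeta'$ in place of $\zeta$ until only points remain. Let $\Res_{x_0}$ be the sum of the finitely many resulting integrals around a point $x_0$. Then $\int_{\mf t_\R}\Phi=\sum_{x_0}\Res_{x_0}\Phi$ for this $\zeta'$.

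Write $\nu=\operatorname{Im}x_0$ and $s=s_{x_0}$. Let $V^+\subset V^s$ be the sum of the weight spaces with weights $\gamma$ such that $\gamma(\nu)>0$. It is a Lagrangian subspace, and $Z=V^+/\!/_{\zeta'}T$ is a compact toric orbifold, possibly empty. A character $\chi$ gives a line bundle $\mc L_\chi$ on $Z$ whose sections are equivariant maps to $\CC_\chi$. We map $\CC[[\mf t]]$ to $H^*(Z)$ by $\chi\mapsto c_1(\mc L_\chi)$.

\begin{lem}\label{LemJK}
Put $y=x-x_0$. For every holomorphic germ $h$ we have
\[\Res_{x_0}\frac{h(y)}{\prod_{\gamma\in V^+}\gamma(y)}=(2\pi\rmi)^r\int_Zh.\]
\end{lem}
\begin{proof}
The functional $\Res_{x_0}$ kills derivatives. In particular it kills homogeneous functions of degree other than $-r$. By~\cite{BV}, such a functional is determined by its values on the fractions $1/\prod_{\gamma\in B}\gamma$, where $B$ is a basis of $\mf t^*$ formed by weights of $V^+$.

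To find these values take $Q=1/\prod\cosh\pi\xi_j$, with the product over the $r$ indices in $B$. Then $\int\Phi$ can also be computed one variable at a time. The two expansions agree for all polynomials $f$ and all positive multiples of $\zeta'$, so they agree term by term. The value is therefore $(2\pi\rmi)^r/|\det B|$ if $\zeta'$ lies in the cone spanned by $B$, and zero otherwise.

So $(2\pi\rmi)^{-r}\Res_{x_0}$ is the Jeffrey--Kirwan residue. The lemma is now the Jeffrey--Kirwan formula for a toric orbifold~\cite{JK,BV}.
\end{proof}

\begin{prop}\label{PropResidues}
There are numbers $c(x_0)$, independent of $\zeta\in\mf C$, such that $\Res_{x_0}(hw_0)=c(x_0)h(x_0)$ for all holomorphic $h$. For $f\in\CC[\mf t]^W$ we have
\begin{equation}\label{EqSeries}
\TC(f)=\frac1{|W|}\sum_{x_0}c(x_0)f(\rmi x_0)e^{2\pi\rmi\zeta(x_0)}.
\end{equation}
These numbers have the following properties.
\begin{enumerate}
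\item If $c(x_0)\ne0$, then $x_0\in W(\sigma_p(m)+\frac\rmi2\rho_p+\rmi Y)$ for some $p$, and $\zeta(\operatorname{Im}x_0)\ge\frac12\zeta(\rho_p)$. Equality holds only on the orbit $W(\sigma_p(m)+\frac\rmi2\rho_p)$.
\item The sum of $c(x_0)/|W|$ over this orbit is $\omega_pf_p^H(m)$.
\item For fixed $\operatorname{Re}x_0$, the number $c(x_0)$ depends only on $\nu$ modulo $2Y$ and on the signs of the $\xi_j(\nu,0)$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose positive roots of $G^s$ so that they are nonnegative on $\nu$. Near $x_0$ we have
\[w_0(x_0+y)=h_0(y)\,\frac{\prod_{\alpha>0}\alpha(y)^2}{\prod_{\gamma\in V^+}\gamma(y)},\]
where $h_0$ is holomorphic and $\alpha$ runs over roots of $G^s$.

The components $(v,e_\alpha v)$ of $\mu_\R$ give a smooth section of $\bigoplus_{\alpha>0}\mc L_\alpha$ on $Z$. Let $P\subset G^s$ be the parabolic subgroup with roots $\alpha(\nu)\ge0$. It preserves $V^+$, so $\mu$ maps $V^+$ to $(\mf g^s/\mf p)^*$. This gives a section of $\bigoplus_{\alpha(\nu)>0}\mc L_\alpha$. The common zeros of the two sections are the solutions of $\mu=0$, $\mu_\R=\zeta'$ in $V^+$, modulo $K\cap T$. The numerator factors as
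\begin{equation}\label{EqEuler}
\prod_{\alpha>0}\alpha^2=e\cdot\prod_{\alpha>0,\ \alpha(\nu)=0}\alpha,
\end{equation}
where $e$ is the Euler class of the sum of the two bundles.

Suppose that $V^+$ contains no vacuum. The map $\mu_\R$ is proper on $V^+$, so the sections have no common zero for $\zeta'$ close to $\zeta$. Then $e=0$, and $\Res_{x_0}(hw_0)=0$ for all $h$ by Lemma~\ref{LemJK}.

Suppose that $V^+$ contains a vacuum $v$. By Lemma~\ref{LemVacua}, after replacing $(\sigma_p,\rho_p)$ by a $W$-conjugate we have $e^{2\pi x_0}=\sigma_p(g^H)$. This means that $x_0=\sigma_p(m)+\rmi\nu$ with $\nu\in\frac12\rho_p+Y$. Since $\dim V_p=2\dim L_p$, the fraction $\prod\alpha^2/\prod\gamma$ has degree $-r$. So the residue is a multiple of $h(x_0)$, and property 3 is clear.

All $\gamma(\nu)$ lie in $\frac12+\Z_{\ge0}$, and all vacua in $V_p$ have the same norm. Therefore
\[\zeta(\nu)=(\nu v,v)=\sum_\gamma\gamma(\nu)|v_\gamma|^2\ge\tfrac12|v_p|^2=\tfrac12\zeta(\rho_p).\]
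Equality means $2\nu v=v$. By freeness $2\nu$ is then conjugate to $\rho_p$ in $L_p$. This proves property 1.

We also have $\zeta(\nu)\ge|\nu v|^2/\max_\gamma\gamma(\nu)$. As $v$ lies in a compact free orbit, this is at least a fixed positive multiple of $|\nu|$. So the sum of residues converges uniformly as $\zeta'\to\zeta$, which proves~\eqref{EqSeries}.

It remains to compute the residue for $\nu=\frac12\rho_p$. Let $L_0$ be the centralizer of $\rho_p$ in $L_p$, let $W_0$ be its Weyl group and $d$ the dimension of its flag variety. By the equality case, the vacua in $V^+$ form the orbit $(K\cap L_0)v_p$.

Let $B\subset P$ be the Borel subgroup. We identify $\mf b/(\mf k\cap\mf t)$ with $\rmi(\mf k\cap\mf l_p)$ by taking the Hermitian part. At a vacuum, the derivative of $\mu_\R$ along the $B$-orbit is the positive definite form $e'\mapsto2|e'v|^2$ on this space. So near the vacua the real equations cut out $(V^+)^{ss}/B$ transversally and with the complex orientation. The map $\mu\colon V^+\to(\mf l_p/\mf p)^*$ is a submersion there, because $d\mu$ maps $(V_p)_k$ onto $(\mf l_p^*)_{k+1}$.

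Thus the zero locus is the flag variety $B\backslash Pv_p$ of $L_0$, cut out transversally. This persists for $\zeta'$ close to $\zeta$. The Chern roots of its tangent bundle are the $-\alpha$, where $\alpha>0$ and $\alpha(\nu)=0$. By~\eqref{EqEuler},
\[c(x_0)=(2\pi\rmi)^r(-1)^d|W_0|\,h_0(0).\]

We compute $h_0(0)$ from~\eqref{EqTangent}. To leading order, a positive root of $L_p$ contributes $(2\pi\alpha(y))^2$ to the numerator of $w_0$, and a weight $\gamma$ of $V^+$ of degree $k$ contributes $2\pi\rmi^k\gamma(y)$ to the denominator. Since $\mf l_p$ lives in even degrees,
\[\sum_{k>0}k\dim(V_p)_k=\dim L_0+\sum_{j>0}2j\dim(\mf l_p)_j\equiv r+2d\pmod4.\]
So these factors give $(2\pi)^{-r}\rmi^{-r-2d}$.

The other factors correspond to the weights $u$ of $F$ with $u(m)>0$. A root of weight $u$ and degree $k$ cancels against the two corresponding weights of $V$, because
\[\cosh\pi\big(u+\tfrac{\rmi(k+1)}2\big)\cosh\pi\big(u+\tfrac{\rmi(k-1)}2\big)=\sinh^2\pi\big(u+\tfrac{\rmi k}2\big).\]
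What is left is the product of $1/(2\cosh\pi(u(m)+\frac{\rmi k}2))$ over the weights of $T_p^+X$, which equals $\omega_pf_p^H(m)$. Hence $c(x_0)=|W_0|\omega_pf_p^H(m)$. This holds at each of the $|W|/|W_0|$ points of the orbit, and property 2 follows.
\end{proof}

\section{Sphere trace on the Coulomb branch}
\label{SecCoulomb}

We first recall why $\TC$ is a twisted trace, following~\cite[Proposition~4.2]{Kl}. We have $(aa')_0(t)=\sum_\lambda a_\lambda(t)a'_{-\lambda}(t+\lambda)$. By~\cite[Theorem~3.1]{Kl}, each term has at most double poles on the hyperplanes $\alpha\in\Z$. It is also divisible by the product of $\xi_j(t,b)+k$ over all $j$ and all $k\in\frac12+\Z$ between $0$ and $\xi_j(\lambda,0)$. So its contour can be shifted by $\rmi\lambda$, which gives $\TC(aa')=\TC(a'g^C(a))$.

Let $\mc A$ be the quantized Coulomb branch over $S=\CC[\mf f][\hbar]$. It is free over $S$, and it is nonnegatively graded by the conical degree. We also have the $\Z$-grading given by $\theta$, and we put $\Delta=\mc A/\mc A\mc A_{<0}$ for this grading. The degree zero part $\Delta_0$ is an algebra that acts on $\Delta$ from the right. \emph{Verma modules} are the fibers of $\Delta$ at the characters of $\Delta_0$.

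Fix $b_0$ such that the $\sigma_p(b_0)$ are distinct in $\mf t/W$. Let $k\le|X^F|$ be the number of points $y\in\mc M_{b_0}^\theta$.

\begin{lem}\label{LemVerma}
For generic $m$ the algebra $\mc A^C$ has exactly $k$ Verma modules $\Delta_y$. Their highest weights are distinct points of $\mf t/W$. The $F^!$-character of $\Delta_y$ is $\prod_\beta(1-e^\beta)^{-1}$, where $\beta$ runs over the tangent weights at $y$ with $\theta(\beta)>0$.

Let $g$ be the generic point of $F^!$ or of a coset of $\theta(\CC^\times)$. Then the quotient of $\mc A^C$ by the span of all $aa'-a'g(a)$, taken over the field of definition of $g$, has dimension $k$ and is spanned by $\CC[\mf t]^W$.
\end{lem}
\begin{proof}
Since $\mc M_0^\theta$ is finite, each $\theta$-graded component of $\Delta$ is a finitely generated $S$-module by the graded Nakayama lemma. Let $\hat S$ be the completion of $S$ at $(b_0,0)$. By the equivariant formal Darboux theorem, the completion of $\mc A$ at $y$ is the formal Weyl algebra of $T_y\mc M_{b_0}$ over $\hat S$. Let $\mathrm{Fock}_y$ be its Fock module. Acting on the vacuum vectors gives a map
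\begin{equation}\label{EqFock}
\Delta\otimes_S\hat S\to\bigoplus_y\mathrm{Fock}_y.
\end{equation}
Modulo the maximal ideal of $\hat S$ the source is the ring of functions on the attracting scheme. By Proposition~\ref{PropFixed} this scheme is a disjoint union of affine spaces, and the map is an isomorphism. The components of the target are free over $\hat S$, so~\eqref{EqFock} is an isomorphism.

Hence over the generic point of $\Spec S$ the algebra $\Delta_0$ is \'etale of rank $k$ and generated by $\CC[\mf t]^W$, and the fibers of $\Delta$ have the stated characters. By homogeneity the same holds at $(b,\hbar)=(\rmi m,1)$ for generic $m$.

Consider the quotient of $\mc A$ by twisted commutators. At $\hbar=0$ it is the ring of functions on $\mc M_b^g\subset\mc M_b^\theta$. Taking $b=0$ shows that it is finitely generated over $S$, with scalars extended to the field of definition of $g$. Taking $b=b_0$ shows that its generic rank is at most $k$. The Verma traces, viewed as formal series, are $k$ twisted traces. Their restrictions to $\CC[\mf t]^W$ are linearly independent, because their leading coefficients are distinct characters. The last claim follows.
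\end{proof}

\begin{prop}\label{PropMatch}
We have $k=|X^F|$. The Verma module $\Delta^C_p$ attached to the fixed point over $\sigma_p(b_0)$ has highest weight $\sigma_p(b)-\frac\hbar2\rho_p$. The part of~\eqref{EqSeries} that belongs to $p$ equals $\omega_pf_p^H(m)\Tr_{\Delta_p^C}(f)$.
\end{prop}
\begin{proof}
Take $\zeta=\ell\theta$ with $\ell>0$, and put $q=e^{-2\pi\ell}$. Let $\mathbb K$ be the field of Hahn series $\sum c_zq^z$, with exponents $z\in\CC$ ordered lexicographically. Both~\eqref{EqSeries} and the Verma traces define $\mathbb K$-valued functionals on $\CC[\mf t]^W$.

These functionals vanish on every $\CC(q)$-linear combination of twisted commutators that lies in $\CC(q)[\mf t]^W$. For~\eqref{EqSeries} this holds because $\TC$ is a twisted trace for every $\ell$, and a convergent series of this form is determined by its sum. By Lemma~\ref{LemVerma},
\[\TC(f)=\sum_yc_y\Tr_{\Delta_y}(f),\qquad c_y\in\mathbb K.\]
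All these functionals satisfy $-q\partial_q\mathrm T(f)=\mathrm T(\theta f)$. By linear independence $q\partial_qc_y=0$, so $c_y\in\CC$.

The coefficient of each power of $q$ is a distribution on $\mf t/W$ with finite support. Elements of $\mc A^C$ are difference operators with shifts in $Y$, so the weights of one Verma module lie in one $\widehat W$-orbit. By Proposition~\ref{PropResidues}, the trace $\TC$ has a nonzero part on each of the orbits $\widehat W(\rmi\sigma_p(m)-\frac12\rho_p)$. These orbits are distinct by (M3). Since $k\le|X^F|$, each of them contains the weights of exactly one Verma module, and $k=|X^F|$.

Comparing leading terms on the orbit of $p$, we see that the highest weight is $\rmi\sigma_p(m)-\frac12\rho_p$ and that $c_y=\omega_pf_p^H(m)$. This holds for all generic $m$. So over $S$ the highest weight is $\sigma_p(b)-\frac\hbar2\rho_p$, and $y$ lies over $\sigma_p(b_0)$. Finally, the $F^!$-degree of a vector in $\Delta_p^C$ is determined by its weight. So the equality of distributions gives the last claim for all $\zeta\in\mf C$.
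\end{proof}

The finite set $\mc M_b^\theta$ is fixed by the connected group $F^!$. So Propositions~\ref{PropFixed}, \ref{PropSmooth} and~\ref{PropMatch} give the following.

\begin{thr}\label{ThrFixed}
The variety $\mc M_0$ has a projective symplectic resolution. For generic $b$ the variety $\mc M_b$ is smooth. It has exactly one $F^!$-fixed point $p^!$ over each $\sigma_p(b)$, and no other fixed points.
\end{thr}

\begin{thr}\label{ThrCoulomb}
For generic $(m,\zeta)$ we have
\[\TC=\sum_p\omega_pf_p^H(m)\Tr_{\Delta_p^C},\qquad \Tr_{\Delta_p^C}(1)=e^{2\pi\rmi\zeta(\sigma_p(m))}f_p^C(\zeta).\]
\end{thr}
\begin{proof}
Proposition~\ref{PropMatch} gives the first formula on $\CC[\mf t]^W$. By property 3 in Proposition~\ref{PropResidues}, the series $\Tr_{\Delta_p^C}(f)$ has quasi-polynomial coefficients on finitely many rational polyhedral cones. So it is an exponential times a rational function of $g$.

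Let $a\in\mc A^C$. By Lemma~\ref{LemVerma} we have $a\equiv\sum_ih_i(g)f_i$ modulo twisted commutators, with $f_i\in\CC[\mf t]^W$ and rational functions $h_i$. This shows that $\Tr_{\Delta^C_p}(a)$ is rational as well. It also proves the first formula for $a$, outside the poles of the coefficients in this relation. The algebra has a countable basis, so the formula holds for generic parameters.

Next we show that $\zeta(\rho_p)=\sum_\beta\zeta(\beta)$. In the formal Weyl algebra at $p^!$, the element $\zeta\in\mc A$ is the symmetrized quadratic Hamiltonian plus a constant $c\in\hat S$. Computing its action on the vacuum vector, we get
\[c-\tfrac\hbar2\sum_\beta\zeta(\beta)=\zeta(\sigma_p(b))-\tfrac\hbar2\zeta(\rho_p).\]
The quaternionic structure on $V$ takes vacua for $\zeta$ to vacua for $-\zeta$. It preserves $\sigma_p$ and changes the sign of $\rho_p$. So the theory is also massive for $-\theta$. The opposite Fock module then gives the same equation with both minus signs replaced by plus signs. Subtracting proves the claim.

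By Proposition~\ref{PropMatch} and property 1 in Proposition~\ref{PropResidues}, $\theta(\beta)>0$ implies $\zeta(\beta)>0$. The second formula now follows from the character in Lemma~\ref{LemVerma}.
\end{proof}

\section{Sphere trace on the Higgs branch}
\label{SecHiggs}

Let $D_\hbar=\CC[V][\hbar]$ with the Moyal product $*$. Let $z_j$ be the coordinate on $N$ of weight $-\xi_j$, and let $y_j$ be the conjugate coordinate. For $\hbar>0$, rescaling the coordinates identifies the reduction of $D_\hbar$ by $\mu+\rmi\zeta$ with the algebra $\mc A^H$ for the parameter $\zeta/\hbar$. Wick's formula gives
\begin{equation}\label{EqWick}
\Big\langle\prod_j(z_jy_j)^{k_j}\Big\rangle_x=\prod_jk_j!\,\Big(\frac\hbar2\tanh\pi\xi_j(x,m)\Big)^{k_j},
\end{equation}
and all other monomials have zero trace.

A \emph{formal trace} is a $\CC[\hbar]$-linear $g^H$-twisted trace $\tau\colon D_\hbar^G\to\CC[\hbar^{\pm1}]$ that has poles of bounded order and vanishes on $(D_\hbar*(\mu+\rmi\zeta)(\mf g))^G$. We say that $\tau$ is \emph{supported on} a subspace $U\subset V$ if $\tau(a^{*k})\to0$ in the $\hbar$-adic topology for every $a\in\CC[V]^G$ that vanishes on $U$.

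We recall the construction of $\Delta_p^H$, compare~\cite[Section~5]{BLPW}. Let $t$ be a variable, and give $t$ and $\hbar$ degree two. Reduce $D_\hbar[t]$ by $\mu+\rmi t\zeta$ in the formal neighborhood of the free orbit $Gv_p$. The result is the formal Weyl algebra of $T_pX$ over $\CC[[t,\hbar]]$, compatibly with $F$ and with the grading. By homogeneity $D_\hbar^G[t]$ preserves the polynomial Fock space $\CC[T_p^+X][t,\hbar]$. The module $\Delta_p^H$ is its specialization at $t=\hbar=1$.

Let $\tau_p$ be the twisted trace of this Fock space at $t=1$, normalized by $\tau_p(1)=1$. It is given by a formula like~\eqref{EqWick} in homogeneous Darboux coordinates. Finitely many monomials contribute in each degree, so $\tau_p$ is a formal trace.

The trace $\tau_p$ is supported on $V_p$. Indeed, the Darboux coordinates cut out the curve of $F$-fixed points through $p$. This curve lies in the image of $V_p$, because $\mu\colon V_p\to\mf l_p^*$ is a submersion at $v_p$. So if $a$ vanishes on $V_p$, it lies in the ideal generated by $\hbar$ and the Darboux coordinates. Then $\tau_p(a^{*k})$ has order at least $k/2$ in $\hbar$.

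For a flat $\Pi$ let $V_\Pi$ be the common fixed space of the elements $s_x$, $x\in\Pi$.

\begin{lem}\label{LemSupport}
Let $\tau$ be a formal trace supported on $V_\Pi$. If $\Pi$ is a point of $W(\sigma_p(m)+\frac\rmi2\rho_p+\rmi Y)$, then $\tau=\tau(1)\tau_p$. For all other flats $\tau=0$.
\end{lem}
\begin{proof}
Suppose that $\tau\ne0$, and let $\bar\tau$ be the coefficient of the lowest power of $\hbar$ that occurs. It is a nonzero functional on $\CC[X_\zeta]$ that kills all $a'(a-g^H(a))$. The fixed point scheme of $g^H$ on the smooth variety $X_\zeta$ is the reduced finite set $X_\zeta^F$. So $\bar\tau$ is a linear combination of evaluations at these points.

The image of $V_\Pi$ in $V/\!/G$ equals the image of $V_\Pi\cap\mu_\R^{-1}(0)$. It is closed, because $\mu_\R^{-1}(0)\to V/\!/G$ is proper. Take a fixed point outside this image. Choose an invariant $a$ that equals one at this point and vanishes on $V_\Pi$ and at the other fixed points. Then $\bar\tau(a^k)=0$ for large $k$, so this point does not occur in $\bar\tau$.

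By hyperk\"ahler rotation, the fixed points in the image correspond to the classes of vacua in $V_\Pi$. If there is such a vacuum, then $\Pi$ is a point by freeness. By Lemma~\ref{LemVacua} this point has the stated form, and the image contains exactly one fixed point. This proves the second claim.

For the first claim apply the same argument to $\tau-\tau(1)\tau_p$. If it were nonzero, its lowest coefficient would be a nonzero multiple of one evaluation. But it vanishes on $1$.
\end{proof}

The fact that each residue is a twisted trace was observed in~\cite[Section~2.7]{GO}. We also need its support.

\begin{lem}\label{LemContourTrace}
Let $C$ be a contour along $\Pi$ from~\eqref{EqContours}, or a contour obtained from it by continuing the process. Then
\[\tau_C(a)=e^{-2\pi\rmi\zeta(\Pi)/\hbar}\int_C\langle a\rangle_x\,e^{2\pi\rmi\zeta(x)/\hbar}w_0(x)\,dx\]
is a formal trace supported on $V_\Pi$.
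\end{lem}
\begin{proof}
On $D^G_\hbar$ the element $s_x$ acts as $g^H$, so $\tau_C$ is a twisted trace.

We check that it vanishes on the ideal. After rescaling we may take $\hbar=1$. Let $a=\sum_ib_i*(\mu+\rmi\zeta)(e_i)$, where $\sum b_i\otimes e_i\in(D\otimes\mf g)^G$. Let the basis $e_i$ consist of root vectors $e_\alpha$ and elements $h\in\mf t$. Invariance gives $[\mu(e_\alpha),b_\alpha]=\sum_h\alpha(h)b_h$. So the twisted trace property on $D$ gives
\[\langle b_\alpha*\mu(e_\alpha)\rangle_x=\sum_h\frac{\alpha(h)\langle b_h\rangle_x}{e^{2\pi\alpha(x)}-1}.\]
The sum over all roots is $\sum_h\langle b_h\rangle_x\sum_{\alpha>0}\alpha(h)\coth\pi\alpha(x)$. Also, inserting $\mu(h)$ acts as $\frac1{2\pi}\partial_h$ on the Fock space trace $\langle\cdot\rangle_x/\prod_j2\cosh\pi\xi_j$. Therefore
\[\langle a\rangle_x\,e^{2\pi\rmi\zeta(x)}w_0(x)=\frac1{2\pi}\sum_h\partial_h\big(\langle b_h\rangle_x\,e^{2\pi\rmi\zeta(x)}w_0(x)\big),\]
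and the integral over $C$ is zero.

Now let $a=\prod(z_jy_j)^{k_j}$. Let $k'$ be the sum of the $k_j$ over the coordinates on $V_\Pi$, and let $k''$ be the sum of the others. The integration starts with an iterated residue transversal to $\Pi$. By~\eqref{EqWick}, the homogeneous terms of $\langle a\rangle_xw_0$ in the transversal variables have degree at least $-n-k'$. The function $\zeta(x)-\zeta(\Pi)$ is linear in these variables. So the exponential contributes a polynomial in $\hbar^{-1}$ of degree at most $n+k'$, and $\tau_C(a)\in\hbar^{k''-n}\CC[\hbar]$. In particular $\tau_C$ is a formal trace.

Give degree two to $\hbar$, degree one to the coordinates normal to $V_\Pi$, and degree zero to the others. The Moyal product does not decrease this degree. So if $a$ vanishes on $V_\Pi$, then $\tau_C(a^{*k})$ has order at least $k/2-n$ in $\hbar$.
\end{proof}

\begin{thr}\label{ThrHiggs}
For generic $(m,\zeta)$ we have
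\[\THi=\sum_p\omega_pf_p^C(\zeta)\Tr_{\Delta_p^H},\qquad\Tr_{\Delta_p^H}(1)=e^{2\pi\rmi\zeta(\sigma_p(m))}f_p^H(m).\]
\end{thr}
\begin{proof}
Apply~\eqref{EqContours} to $\THi(a)$, with $\zeta'=\zeta$. By Lemmas~\ref{LemSupport} and~\ref{LemContourTrace}, the contours along flats of positive dimension contribute zero. So do all the point contours obtained from them by continuing the process. Hence $|W|\THi(a)$ is the sum of $\Res_{x_0}$ of the integrand. By the same lemmas, the only nonzero terms come from $x_0\in W(\sigma_p(m)+\frac\rmi2\rho_p+\rmi Y)$, and
\begin{equation}\label{EqHiggsResidue}
\Res_{x_0}\big(\langle a\rangle_x\,e^{2\pi\rmi\zeta(x)}w_0\big)=c(x_0)e^{2\pi\rmi\zeta(x_0)}\,\tau_p(a)|_{\hbar=1}.
\end{equation}
We sum over $x_0$ using Proposition~\ref{PropMatch} and Theorem~\ref{ThrCoulomb}:
\[\THi=\sum_p\omega_p\,e^{2\pi\rmi\zeta(\sigma_p(m))}f_p^H(m)f_p^C(\zeta)\,\tau_p|_{\hbar=1}.\]

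It remains to compute $\Tr_{\Delta^H_p}(1)$. Let $\chi\in\mf f^*$ be the highest weight of $\Delta_p^H$, so that
\[\Tr_{\Delta_p^H}(1)=e^{2\pi\chi(m)}\prod_u(1-\varepsilon_ue^{-2\pi u(m)})^{-1}.\]
For $m'\in\mf f$, inserting $a=\mu(m')$ acts as $\frac1{2\pi}\partial_{m'}$ both on this trace and on the left side of~\eqref{EqHiggsResidue}. Take $x_0=\sigma_p(m)+\frac\rmi2\rho_p$. We find that $\Tr_{\Delta_p^H}(1)$ and $e^{2\pi\rmi\zeta(\sigma_p(m))}f_p^H(m)$ have the same logarithmic derivative in $m$. So $\chi=\rmi\zeta\circ\sigma_p-\frac12\sum u$, and the two functions are equal.
\end{proof}

\appendix
\section{Springer sheaves and semistable points}
\label{SecAppendix}

Here we prove the auxiliary statement used in Lemma~\ref{LemLowest}. A closely related statement appears as a hypothesis in~\cite{W1}. The argument is the equivariant Morse theory of Atiyah and Bott~\cite{AB} applied on the cotangent bundle. This idea was used for $D$-modules by McGerty and Nevins~\cite{MN}.

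Let $G$ be any connected reductive group, $N$ a representation without zero weights, and $\theta$ a character of $G$. The roots and the weights of $N$ cut $\mf t_\R$ into chambers. For a chamber $c$ let $B_c\subset G$ and $N_c\subset N$ be the Borel subgroup and the subspace given by the roots and weights that are positive on $c$. The \emph{Springer sheaf} $\mc F_c$ is the direct image of the constant sheaf under $G\times^{B_c}N_c\to N$. Put $\mc F=\bigoplus_c\mc F_c$ and $R=\Ext_G^*(\mc F,\mc F)$. Let $I\subset R$ be the ideal generated by the idempotents of the chambers that contain points with $\theta<0$.

\begin{prop}\label{PropAppendix}
If $\mu^{-1}(0)^{ss}$ is empty, then $I=R$. If it is one free $G$-orbit, then $R/I$ is zero or a matrix algebra, and $H_G^{>0}(pt)$ acts on it by zero.
\end{prop}

For a cocharacter $\lambda$ let $P\supset L$ be the corresponding parabolic and Levi subgroups. For a representation $E$ consider the maps $E^\lambda\xleftarrow{\pi}E_{\ge0}\xrightarrow{i}E$. Hyperbolic restriction is the functor $h_\lambda=\pi_*i^!\colon D^b_G(E)\to D_L^b(E^\lambda)$. Its left adjoint $\Ind_\lambda$ sends a Springer sheaf of $(L,N^\lambda)$ to a shift of $\mc F_c$, where $\lambda$ lies in the closure of $c$.

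The sheaf $h_\lambda\mc F_c$ is a direct sum of shifts of Springer sheaves of $(L,N^\lambda)$. Indeed, stratify $G/B_c$ by $P$-orbits. Over each orbit the preimage of $N_{\ge0}$ is an affine space bundle over a Springer space of $(L,N^\lambda)$. This gives a filtration with the required subquotients, and it splits by purity.

We use the sheaf $\muhom(\mc F,\mc G)$ on $V=T^*N$ from~\cite{KS}. Its equivariant cohomology is $\Ext^*_G(\mc F,\mc G)$, and it is supported on $\mu^{-1}(0)$.

\begin{lem}\label{LemHyperbolic}
Up to a shift, $h_\lambda\muhom(\mc F,\mc G)\cong\muhom(\mathbb Dh_\lambda\mathbb D\mc F,h_\lambda\mc G)$, naturally in $\mc G$.
\end{lem}
\begin{proof}
The sheaf $\muhom(\mc F,\mc G)$ is obtained from $\mc G\boxtimes\mathbb D\mc F$ by specialization along the diagonal followed by the Fourier--Sato transform. Hyperbolic restriction commutes with exterior products. It commutes with nearby cycles~\cite{Ri}, hence with specialization.

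The Fourier--Sato transform commutes with $i^!$ and $\pi_*$ in the base. In the fiber it turns them into $({}^ti)_*$ and $({}^t\pi)^!$ up to shifts~\cite[Section~3.7]{KS}. The fiber product of ${}^ti$ and ${}^t\pi$ is $(N^*)_{\ge0}$. So by base change $({}^t\pi)^!({}^ti)_*$ is hyperbolic restriction on $N^*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropAppendix}]
We use the Kirwan--Ness stratification of $V\setminus V^{ss}$, see~\cite{Ho}. Each stratum has the form $S=G\times^P\pi^{-1}(Z)$, where $\theta(\lambda)<0$ and $Z$ is an $L$-invariant open subset of $V^\lambda$. The strata can be removed one at a time, so that $S$ is closed in the remaining open set $U$. Let $j\colon U\setminus S\to U$ be the inclusion. For $\mc K=\muhom(\mc F,\mc G)$ we have, up to a shift,
\[M(\mc G):=H^*_{G,S}(U,\mc K)\cong H_L^*(Z,h_\lambda\mc K).\]

First we show that $M(\mc F)\to H_G^*(U,\mc K)$ is injective. Let $e\in H^*_L(pt)$ be the Euler class of $V/V^\lambda$. By Lemma~\ref{LemHyperbolic}, the sheaf $h_\lambda\mc K$ is equivariant for $L'=L/\lambda(\CC^\times)$. Hence $M(\mc F)=H^*_{L'}(Z,h_\lambda\mc K)[\theta]$. The class $e$ is a polynomial in $\theta$ whose leading coefficient is a nonzero number, so it acts injectively on $M(\mc F)$.

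On the other hand, the kernel of $M(\mc F)\to H^*_G(S,\mc K)$ is a quotient of
\[H_G^*(S,j_*j^*\mc K)=H_L^*(Z,j_*j^*\mc K).\]
Near $Z$ the set $U\setminus S$ does not meet $V^\lambda$, and $e$ vanishes on $V\setminus V^\lambda$. So $e$ kills this kernel, and the kernel is zero.

It follows that the long exact sequences break into short ones. The map of left $R$-modules
\[R\to H_G^*(V^{ss},\muhom(\mc F,\mc F))\]
is surjective, and its kernel $J$ has a finite filtration by the modules $M(\mc F)$.

Next we show that $IM(\mc F)=M(\mc F)$. By Lemma~\ref{LemHyperbolic} the functor $M$ factors through $h_\lambda$. The counit $\Ind_\lambda h_\lambda\mc F\to\mc F$ becomes split surjective after applying $h_\lambda$, so it induces a surjection on $M$. Its source is a sum of shifts of sheaves $\mc F_c$ with $\lambda$ in the closure of $c$, and the idempotents of these chambers lie in $I$. This proves the claim. Therefore $J=IJ\subset I$.

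If $\mu^{-1}(0)^{ss}$ is empty, then $J=R$, so $I=R$. Suppose that it is a free orbit $Gv$, with $v$ lying over $n\in N$. Then $R/J$ is the cohomology of the stalk of $\muhom(\mc F,\mc F)$ at $v$. By~\cite[Theorem~6.1.2]{KS} this is the graded endomorphism algebra of $\mc F$ in the microlocal category $D^b(N;v)$.

Near $v$ the variety $\mu^{-1}(0)$ is the conormal bundle to $Gn$. By~\cite[Proposition~6.6.1]{KS}, the object $\mc F$ is isomorphic in $D^b(N;v)$ to a sum of shifts of the constant sheaf on $Gn$. So $R/J$ is zero or a matrix algebra, and the same holds for its quotient $R/I$. Central elements of positive degree in a graded matrix algebra are zero.
\end{proof}

\end{document}
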